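# Edge coloring in time $2^{O(n^{2-\varepsilon})}$, and in polynomial time on dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the chromatic index of an $n$-vertex graph in deterministic time $2^{O(n^{2-\varepsilon})}$, for an absolute constant $\varepsilon>0$. It was open whether time $2^{o(n^2)}$ is possible. The algorithm rests on a structure theorem: every graph decomposes into $O(n^{1-2\varepsilon})$ bipartite graphs whose maximum degrees sum to exactly its chromatic index. We also compute the chromatic index in time $f(\lceil n/\Delta\rceil)\,n^{O(1)}$, where $\Delta$ is the maximum degree. Thus Edge Coloring is polynomial for $\Delta\ge\delta n$, for every fixed $\delta>0$. It is also fixed-parameter tractable in the number of vertices of maximum degree, which answers a question of Galby, Lima, Paulusma and Ries.

## 1. Introduction

Graphs are finite and simple. The chromatic index $\chi'(G)$ is $\Delta$ or $\Delta+1$ by Vizing's theorem, and deciding which is NP-hard [13]. Maximum Edge-Colorable Subgraph (ECS) asks, more generally, for a largest subgraph that has a proper edge coloring with $D$ colors.

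Grüttemeier, Komusiewicz and Morawietz [11] reduce ECS to instances with $O(\xi D)$ vertices, where $\xi$ is the edge-deletion distance to maximum degree $D-1$. For Edge Coloring they obtain $O(h\Delta)$ vertices, where $h$ is the number of vertices of maximum degree. When the number of colors is large, the reduced instance is a large dense graph. This paper is about the complexity of such instances.

### Previous results

**Exact algorithms.** On graphs with $m$ edges, Edge Coloring can be solved in time $2^m n^{O(1)}$ [3]. Akmal and Koana [1] improved this to randomized time $2^{m-3n/5}n^{O(1)}$. Both bounds are $2^{\Theta(n^2)}$ on dense graphs, and the existence of a $2^{o(n^2)}$ algorithm is a well-known open problem; see [14]. For *list* edge coloring, Kowalik and Socała [14] ruled out such an algorithm under the Exponential Time Hypothesis (ETH).

**Large maximum degree.** Chen, Folz and Shan [4] recently proved the Overfull Conjecture for large graphs, extending the 1-factorization theorem of [5]. They obtain a polynomial algorithm for $\Delta\ge 2\lfloor (n-1)/8\rfloor$, and for regular graphs with $\Delta\ge2\lfloor n/10\rfloor$. They also show that the overfull criterion fails below these bounds. Another version of that preprint treats regular graphs of degree down to about $n/6$, and gives an algorithm that is fixed-parameter tractable in, roughly, $n-4\Delta$.

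**Few vertices of maximum degree.** Galby, Lima, Paulusma and Ries [9] proved fixed-parameter tractability in $h$ for a fixed number of colors. They asked for the complexity when the number of colors is part of the input.

### New results

Put $\varepsilon=10^{-6}$. We make no attempt to optimize this constant.

**Theorem 1.** Every $n$-vertex graph $G$ is the edge-disjoint union of $O(n^{1-2\varepsilon})$ bipartite graphs whose maximum degrees sum to $\chi'(G)$.

**Theorem 2.** An optimal edge coloring of an $n$-vertex graph can be found in deterministic time $2^{O(n^{2-\varepsilon})}$. The same bound holds for ECS with any number of colors.

Under ETH, Theorem 2 separates edge coloring from list edge coloring.

**Theorem 3.** There is a computable function $f$ such that the chromatic index of an $n$-vertex graph of maximum degree $\Delta\geq1$ can be computed in deterministic time $f(\lceil n/\Delta\rceil)\,n^{O(1)}$.

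**Corollary 4.** Edge Coloring is fixed-parameter tractable in $h$ alone. ECS is polynomial for every fixed $\xi$, with the number of colors part of the input.

### Method

We contract the graph to a multigraph with few vertices and show that suitable colorings of the contraction lift back to the graph. The lift splits the edges exactly among random cuts, so that each cut receives a regular graph. Kőnig's theorem, which says that bipartite graphs have $\chi'=\Delta$, then colors each piece.

Colorings of contractions are the *outlines* of Hilton's amalgamation method [12]. Decompositions into few regular bipartite graphs were obtained for pseudorandom graphs by Ferber, Frederickson, Mao, Yepremyan and Zhu [7]. We also use dependent random choice [8], the support reduction of Eisenbrand and Shmonin [6], Beck–Fiala rounding [2], a coning argument in the spirit of Gromov [10], and the idea of absorption [17]. We prove the versions we need.

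Implied constants are absolute. We use the inequalities of Chebyshev, Chernoff–Hoeffding and McDiarmid. The last says that a function of independent variables, which changes by at most $c_i$ when variable $i$ changes, deviates from its mean by $a$ with probability at most $2\exp(-2a^2/\sum c_i^2)$.

## 2. Frames and outlines

A **frame** of $G$ is a partition of $V(G)$ into *parts*. Parts with one vertex are **hubs**, and the others are **clusters**. For parts $X,Y$, possibly equal, the set of edges with one end in $X$ and the other in $Y$ is called a **bundle** if it is nonempty.

An **outline** is an edge coloring, not necessarily proper, in which every color has total degree exactly $|X|$ on every part $X$. A 1-factorization is an outline for every frame. We write $x_c(B)$ for the number of edges of color $c$ in the bundle $B$.

For distinct vertices $u,v$ of a cluster $X$, a **linking path** is a path $u=v_0,v_1,\dots,v_6=v$ with $v_2,v_4\in X$. The cluster is **$\alpha$-linked** if every such pair has at least $\alpha n^5$ linking paths. In that case $|X|\ge\sqrt\alpha\,n$, and all vertices of $X$ have degree at least $\alpha n$.

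The following count will be used repeatedly.

> **(∗)** Forbid at most $\beta n$ vertices other than $u,v$, and forbid a set of edges containing at most $\beta n$ edges at each remaining vertex. Then at most $11\beta n^5$ paths of length six from $u$ to $v$ use something forbidden.

Indeed, each of the five inner vertices and six edges accounts for at most $\beta n^5$ paths.

**Lemma 5.** Let $G$ be $D$-regular, with $\delta=D/n>0$ and $n\ge2^{40}\delta^{-18}$. In polynomial time one can partition $V(G)$ into $2^{-33}\delta^{18}$-linked clusters.

*Proof.* Put $\lambda=\delta^4/128$. Call two vertices, possibly equal, *partners* if they have at least $\lambda n$ common neighbors. Since $\sum_v|N(u)\cap N(v)|=D^2$, every vertex $u$ has at least $D-\lambda n^2/D\ge D/2$ partners.

We extract disjoint sets, called cores, while the set $U$ of remaining vertices has size at least $D/4$. For a random vertex $w$, let $K_0=N(w)\cap U$, and let $b$ count the ordered non-partner pairs in $K_0$. Then $\mathbb E|K_0|=\delta|U|$ and $\mathbb Eb\le\lambda|U|^2$. So some $w$, which we find by trying all vertices, satisfies
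$$|K_0|^2-64\delta^{-2}b\ge\delta^2|U|^2/2 .$$
Delete the vertices with more than $|K_0|/4$ non-partners in $K_0$. There are at most $|K_0|/16$ of them. The resulting core $K$ has at least $\delta^2n/8$ vertices and at most $\delta^2|K|^2/32$ ordered non-partner pairs. Each of its vertices has at least $|K|/2$ partners in $K$.

At the end, each remaining vertex has at least $\delta n/4$ partners in the cores. Hence it has at least $\delta|K|/4$ partners in some core $K$, and we attach it to that core. This defines the clusters.

Let $u,v$ lie in the cluster with core $K$. There are at least
$$(\delta^2/16-\delta^2/32)|K|^2\ge2^{-11}\delta^6n^2$$
pairs $(v_2,v_4)\in K^2$ such that consecutive terms of $u,v_2,v_4,v$ are partners. Each pair gives at least $(\lambda n)^3$ walks of length six. This makes at least $2^{-32}\delta^{18}n^5$ walks, and at most $20n^4$ of them are not paths. ∎

**Lemma 6 (balancing).** Let $S$ be a union of bundles. If there is an outline that is proper on $S$, then there is one with the same set of colors that is proper on $S$ and satisfies $|x_a(B)-x_b(B)|\le2$ for all colors $a,b$ and all bundles $B\not\subseteq S$.

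*Proof.* Choose an outline, proper on $S$, that minimizes $\sum_c\sum_{B\not\subseteq S}x_c(B)^2$. Suppose that $x_a(B_0)\ge x_b(B_0)+3$ for some $B_0\not\subseteq S$.

Consider the edges of colors $a$ and $b$. In each bundle $B\not\subseteq S$, set aside $\min\{x_a(B),x_b(B)\}$ edges of each color. In every part, the remaining edges have equally many $a$-ends and $b$-ends. Pair these ends, always pairing the ends of two $S$-edges that meet at a vertex. This splits the edges into alternating closed trails of the contracted multigraph. Swapping the colors on a trail gives another outline that is proper on $S$.

At least three edges of $B_0$ remain, all of color $a$. If they lie on a single trail, then two of them are traversed in the same direction. Exchange the mates of their terminal ends. This splits the trail into two, each containing an edge of $B_0$, and breaks no pair of $S$-edges.

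So we may assume that some trail contains some but not all of the remaining edges of $B_0$. Swap its colors. If a bundle $B\not\subseteq S$ has $j$ edges on the trail, the objective changes on $B$ by $-2j(|x_a(B)-x_b(B)|-j)\le0$. The change is negative for $B_0$, a contradiction. ∎

## 3. Splitting degree errors into squares

Let a set $X$ have bipartitions $X=X_t^+\cup X_t^-$ for $t\in[T]$. We call $X_t^+$ and $X_t^-$ the two *opposite cells* with index $t$. A **square** is a vector
$$\mathbf 1_{u,s}-\mathbf 1_{u,t}-\mathbf 1_{v,s}+\mathbf 1_{v,t}\in\mathbb Z^{X\times[T]}, \tag{1}$$
where $u\ne v$, $s\ne t$, and $u,v$ share a cell with index $s$ and a cell with index $t$.

**Lemma 7.** Suppose that $T\le|X|$ and that any three cells with distinct indices share at least $|X|/10$ elements. Let $b_1,\dots,b_T\ge1$ satisfy $\max_t b_t\le\frac1{10}\sum_t b_t$. Let $g\in\mathbb Z^{X\times[T]}$ satisfy
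$$|g(v,t)|\le b_t,\qquad \sum_t g(v,t)=0,\qquad \sum_{v\in X_t^+}g(v,t)=\sum_{v\in X_t^-}g(v,t)=0 .$$
Then $g$ is a sum of squares such that each $(v,t)$ lies in the support of $O(b_t)$ of them.

*Proof.* If $v$ lies in a cell $C$ with index $t$, write $[v,C]=\mathbf 1_{v,t}$. A *circuit* is a cyclic sequence $C_1,v_1,\dots,C_\ell,v_\ell$ with $v_j\in C_j\cap C_{j+1}$. Its *value* is $\sum_j([v_j,C_j]-[v_j,C_{j+1}])$.

For each $(v,t)$, draw $|g(v,t)|$ arcs between $v$ and its cell with index $t$. Direct them towards $v$ if $g(v,t)>0$, and away from $v$ otherwise. In-degrees equal out-degrees, so this digraph splits into directed cycles. Hence $g$ is a sum of values of circuits, each with at most $2T$ cells, all distinct. Each $(v,t)$ occurs at most $b_t$ times, and cells with index $t$ occur at most $|X|b_t$ times in total.

Let $C$ be a cell opposite to none of $C_{j-1},C_j,C_{j+1}$. We can *replace $C_j$ by $C$* in three moves:

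1. Change $v_{j-1}$ to an element of $C_{j-1}\cap C_j\cap C$.
2. Change $v_j$ to an element of $C_j\cap C_{j+1}\cap C$.
3. Change $C_j$ to $C$.

Both intersections have size at least $|X|/10$. Each move changes the value by a square or by zero.

For each circuit choose a cell $C^*$. If its opposite occurs in the circuit, first replace that occurrence by a cell $C^{**}$ whose index differs from those of $C^*$ and the two neighboring cells. Then replace every cell in turn by $C^*$. The final value is zero, so $g$ is a sum of squares. It remains to spread out the choices.

*Choosing cells.* A circuit of length $\ell$ puts load $\ell+1$ on the index of $C^*$, and also on that of $C^{**}$ if it is used. The total load is $O(|X|\sum b_t)$. Always choose an allowed index that minimizes its current load divided by $b_t$. At most three indices are disallowed, so this minimum is $O(|X|)$. The final load of $t$ is therefore $O(|X|b_t+T)=O(|X|b_t)$. Each original occurrence of a cell takes part in $O(1)$ replacements. Thus index $t$ takes part in $O(|X|b_t)$ replacements altogether.

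*Choosing elements.* Each new element is chosen from an intersection of at most three cells. Charge the choice to their indices. For a large constant $K$, fewer than $|X|/30$ elements can have been charged $Kb_t$ times to a given index $t$. So we can always choose an element that is below this threshold for all the relevant indices.

A chosen element takes part in at most three squares: when it enters, in move 3, and when it leaves. These squares involve only the indices charged. An original element takes part in at most one square, on its two original cells. The bound follows. ∎

## 4. The lifting theorem

From now on, $q=\lfloor n^{1/200}\rfloor$.

We allow a set $P$ of **pinned** edges. It is needed only for Theorem 3; for Theorems 1 and 2 one can take $P=\emptyset$ and $p=0$ below. In this section, bundles are those of $G-P$. The **type** of a color is the multigraph that its edges form on the set of parts, with pinned edges marked. Loops are allowed, and each part $X$ has degree $|X|$ in every type.

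**Theorem 8.** There are absolute constants $\alpha_0>0$ and $n_0$ such that the following holds. Let $n\ge n_0$, $q^{-1/100}\le\alpha\le\alpha_0$ and $\rho=\alpha^8$. Let $p\ge0$ be an integer with $4^p\le q$. Let $G$ be a $D$-regular graph on $n$ vertices, with a frame of at most $q$ parts whose clusters are $\alpha$-linked. Suppose that an outline of $G$ with $D$ colors and a set $P$ satisfy these conditions.

- **(A1)** The pinned edges of each color form a matching of size at most $p$. At most $\rho D$ colors have pinned edges, and these colors occupy at most $\rho|B|$ edges of each bundle $B$.
- **(A2)** Each bundle $B$ has at least $n/q$ edges, and any $2p+1$ cluster vertices meet at most $\rho|B|$ of them.
- **(A3)** $\bigl|x_c(B)-|B|/D\bigr|\le4$ for every color $c$ and bundle $B$.
- **(A4)** At most $q$ types occur.

Then $G$ is the edge-disjoint union of at most $q^4$ regular bipartite spanning subgraphs. In particular, $\chi'(G)=D$.

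*Proof.* Put $\gamma=\alpha^2$. We have $D\ge\alpha n$ and $1/q\le\alpha^{100}$, and there are at most $\alpha^{-1/2}$ clusters. Put $\kappa_B=1/4$ if $B$ joins two different clusters, and $\kappa_B=1/2$ otherwise. By (A2), no bundle joins two hubs.

Call a bundle, and each of its edges, **heavy** if the bundle has at least $D/\gamma$ edges. Heavy edges avoid hubs. A cluster vertex has at most $\rho D+q+\alpha^{-1/2}\rho D/\gamma\le\gamma n$ edges that are not heavy. By (∗), any two vertices of a cluster have at least $\alpha n^5/2$ linking paths made of heavy edges.

### Step 1. Orienting the types

Let $\mu_x$ be the number of colors of type $x$. Call $x$ *abundant* if it has no pinned edges and $\mu_x\ge D/q^4$. Colors of other types are *scarce*. There are at most $\rho D+D/q^3\le2\rho D$ scarce colors. They occupy at most
$$\rho|B|+(D/q^3)(|B|/D+4)\le2\rho|B|$$
edges of a bundle $B$.

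A **kind** is a pair $(x,x')$ of occurring types with $x$ abundant. For each kind, we orient both multigraphs so that every part $X$ has the same out-degree $o(X)$ in both.

First, in each bundle $B$, take $\min\{x(B),x'(B)\}$ unpinned edges of each type. Orient them identically, as evenly as possible between the two directions. By (A3), at most eight edges per bundle remain. The remainders of $x$ and $x'$, including pinned edges, have equal degrees. They therefore split into closed trails alternating between $x$ and $x'$. Along each trail, orient the $x$-edges forwards and the $x'$-edges backwards. This gives equal out-degrees.

In either oriented type, let $y(X,Y)$ count the unpinned edges directed from $X$ to $Y$. For clusters $X,Y$ with bundle $B$, we have
$$y(X,Y)=2\kappa_B|B|/D+O(1). \tag{2}$$
Also $o(X)=|X|/2+O(q)$ for every cluster $X$.

### Step 2. Choosing cuts

A random *cut* $(V^+,V^-)$ of a given kind is obtained by putting a uniformly random $o(X)$-subset of each part $X$ into $V^+$, independently. The side of a hub is determined by the kind. Any $j\le2p+4$ cluster vertices take prescribed sides with probability $(1+O(n^{-1/2}))2^{-j}$.

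Let $(X,Y)$ be an ordered pair of parts with bundle $B$, such that $X\cap V^+$ and $Y\cap V^-$ are nonempty. The **slot** $(X,Y)$ of the cut is the set of edges of $B$ between these two sets. Every unpinned edge crossing the cut lies in exactly one of its slots. Call the cut *even* if every slot has $(1\pm\gamma)\kappa_B|B|$ edges.

Conditioned on any sides for at most $2p$ cluster vertices, the cut is even with probability at least $1-\gamma$. To see this, ignore the at most $\rho|B|$ edges meeting those vertices. The size of a slot then has mean $(1+O(\rho))\kappa_B|B|$. By (A2), its variance is $O(\rho|B|^2)$ if $X$ and $Y$ are clusters, and $O(n^{-1/2}|B|^2)$ if one is a hub. Chebyshev's inequality bounds the total failure probability by
$$O\bigl(\alpha^{-1}\rho\gamma^{-2}+q^2n^{-1/2}\gamma^{-2}\bigr)\le\gamma .$$

For each kind, take $N=q^2$ independent random cuts conditioned on being even. Number all these cuts $t=1,\dots,T$, so that $q^2\le T\le q^4$. With high probability they have the following properties.

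- **(R1)** Fix a kind, a slot $(X,Y)$, and edges $e,f$ of its bundle $B$. Then $e$ lies in this slot for $(\kappa_B+O(\gamma))N$ cuts of that kind, and both edges do for at least $N/20$ of them.
- **(R2)** For every scarce color $c$, of type $x'$, and every abundant $x$, some cut of kind $(x,x')$ *suits* $c$. This means that the pinned edges of $c$, directed as in the oriented type, all go from $V^+$ to $V^-$.
- **(R3)** Every vertex has $(1\pm\gamma)D/2$ edges crossing each cut. In each cluster $X$, any three cells from distinct cuts share at least $|X|/10$ vertices.
- **(R4)** If two vertices of a cluster are separated by neither of two distinct cuts $s,t$, then they have at least $2^{-12}\alpha n^5$ linking paths whose edges are heavy and cross both cuts.

For (R1), conditioning on evenness changes probabilities by $O(\gamma)$. The two probabilities in question are thus $\kappa_B+O(\gamma)$ and at least $1/16-O(\gamma)$. Hoeffding's inequality applies because $\gamma^2N\ge q$.

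For (R2), the pinned edges of $c$ form a matching, and their hub ends are automatically on the correct side. So a cut suits $c$ and is even with probability at least $4^{-p}/2\ge1/(2q)$. All $N$ cuts fail with probability at most $e^{-q/2}$.

For (R3) and (R4), first place cluster vertices by independent fair coins. Each heavy linking path in (R4) then qualifies with probability $4^{-5}$, and each inner vertex lies on at most $5n^4$ paths. By McDiarmid's inequality, each individual assertion fails with probability at most $e^{-\sqrt n}$. Our distribution of a cut is the coin distribution conditioned on an event of probability at least $n^{-q}/2$. Each assertion involves at most three cuts, so a union bound still applies.

Fix cuts satisfying (R1)–(R4).

### Step 3. Assigning colors to cuts

Attach every scarce color to an abundant type, so that type $x$ gets at most $5\rho\mu_x$ of them. This is possible because $\sum_x\lfloor5\rho\mu_x\rfloor\ge5\rho D/2-q\ge2\rho D$, the sum being over abundant types.

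If a scarce color of type $x'$ is attached to $x$, assign it to a cut of kind $(x,x')$ that suits it. Assign $\lceil1/\gamma\rceil$ colors of type $x$ to the same cut. In total this uses at most $\gamma\mu_x$ colors of type $x$.

Next give all cuts of kinds $(x,\cdot)$ an equal number, as large as possible, of the remaining colors of type $x$. Call these colors *standard*. Give the fewer than $q^3$ leftover colors of type $x$ to distinct cuts of these kinds.

Let cut $t$ receive $d_t$ colors. Then
$$\sum_t d_t=D,\qquad D/(2q^7)\le d_t\le D/10 .$$
At most $\gamma d_t$ colors of cut $t$ are scarce. Nonstandard colors occupy $O(\gamma|B|)$ edges of every bundle $B$.

The **demand** $z_t(X,Y)$ of a slot is the sum of $y(X,Y)$ over the colors assigned to $t$, using the orientations for the kind of $t$. The demands of all slots of a bundle $B$, over all cuts, sum to $|B|$. If $B$ is heavy, (2) shows that each demand is at least $d_t|B|/(4D)\ge|B|/(8q^7)$.

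Our goal is to assign every edge to a cut that it crosses, so that cut $t$ receives a $d_t$-regular graph.

### Step 4. Planting paths

Put $\pi=q^{-9}$. Independently for each heavy edge, *plant* it in at most one cut, choosing each cut that it crosses with probability $\pi$. With high probability the following hold.

- **(P1)** Each cut has at most $2\pi n$ planted edges at any vertex, and at most $2\pi|B|$ in any bundle $B$.
- **(P2)** For vertices and cuts $s,t$ as in (R4), at least $n^5/q^{55}$ linking paths have their edges planted in $s,t,s,t,s,t$, in this order.

Chernoff's inequality gives (P1). In (P2), the expectation is at least $2^{-12}\alpha\pi^6n^5\ge2n^5/q^{55}$. An edge at an endpoint lies on at most $n^4$ of the paths, and any other edge lies on at most $8n^3$. McDiarmid's inequality therefore gives failure probability $\exp(-\Omega(n/q^{110}))$.

Fix such a planting. Call an edge **free** if it is neither pinned nor planted.

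### Step 5. An exact fractional assignment

We consider weights $w_t(e)\ge0$ that vanish unless $e$ crosses $t$. A pinned edge has weight 1 in the cut of its color, and a planted edge has weight 1 in the cut where it is planted. Their other weights are zero. We want:

- **(W1)** $\sum_t w_t(e)=1$ for every edge $e$.
- **(W2)** Every slot of every cut $t$ has $w_t$-weight equal to its demand.
- **(W3)** The error $g(v,t)=\sum_{e\ni v}w_t(e)-d_t$ is zero for all $v,t$.

Condition (W1) implies $\sum_tg(v,t)=0$. Under (W2), the total $w_t$-degree of $X\cap V_t^+$ is the sum of the out-degrees of $X$ over the colors of $t$. This is $d_t|X\cap V_t^+|$. The same holds for $X\cap V_t^-$ with in-degrees. So under (W1) and (W2), $g$ vanishes at hubs and satisfies the zero-sum conditions of Lemma 7 on each cluster.

*Achieving (W2).* In each slot, spread the demand not met by planted edges uniformly over the free edges. By evenness and (P1), each gets weight
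$$(1+O(\gamma))\,\frac{z_t(X,Y)}{\kappa_B|B|}. \tag{3}$$

*Achieving (W1).* For free edges $e,f\in B$, let $K(e,f)$ be the sum of these uniform weights over all slots, of all cuts, that contain both edges.

Fix a kind and a slot of $B$. The standard colors contribute the same amount $a$ to its demand in each of the $N$ cuts. By (R1), they contribute $(1+O(\gamma))Na/|B|$ to $K(e,e)$, and at least $(1-O(\gamma))Na/(10|B|)$ to $K(e,f)$. The numbers $Na$ sum to $(1-O(\gamma))|B|$, and nonstandard colors contribute $O(\gamma)$ in total. Hence
$$K(e,e)=1+O(\gamma),\qquad K(e,f)\ge1/20 .$$

The number $K(e,e)$ is the current total weight of $e$, and its average over the free edges of $B$ is exactly 1. Choose rational amounts $\tau(e,f)\ge0$ to move from edges of total weight above 1 to edges of total weight below 1, so that all totals become 1. In each common slot of $e$ and $f$, with uniform weight $\omega$, move $\tau(e,f)\omega/K(e,f)$ from $e$ to $f$.

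This gives (W1) and preserves (W2). Each weight changes by a factor $1+O(\gamma)$, so (3) still holds.

*Achieving (W3).* By (2) and (3), a free edge $e\in B$ that joins two cluster vertices and crosses $t$ has
$$w_t(e)=(1+O(\gamma))\,2d_t/D+O(d_t/|B|).$$
In particular, $w_t(e)\ge d_t/D$ if $e$ is heavy.

At a cluster vertex, these edges have total weight $(1+O(\gamma))d_t+O(\alpha^{-1/2}\rho d_t)$, by (R3), (P1), (A1) and (A2). Free edges to hubs add $O(q^2d_t/n)$, pinned edges add at most $\gamma d_t$, and planted edges add at most $2\pi n$. Thus $|g(v,t)|=O(\gamma d_t)$.

Clear denominators and apply Lemma 7 in each cluster, with $b_t$ proportional to $d_t$. This writes $g$ as a nonnegative combination of squares, in which the squares containing a given $(v,t)$ have total coefficient $O(\gamma d_t)$.

Consider the square (1) and a heavy linking path from $u$ to $v$ whose edges cross both $s$ and $t$. To **switch** the path by $\eta$, move weight $\eta$ from $s$ to $t$ on its first, third and fifth edges, and from $t$ to $s$ on the others. This subtracts $\eta$ times the square from $g$ and preserves (W1). It also preserves (W2). Indeed, $v_0,v_2,v_4,v_6$ lie in one cluster and on one side of each cut, so the two edges at each of $v_1,v_3,v_5$ share a slot in both cuts.

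For each square, spread its coefficient uniformly over the paths from (R4) that use only free edges, and switch these paths. There are $\Omega(\alpha n^5)$ of them, by (P1) and (∗).

Fix an edge $e$ and a cut $t$. The squares involving $t$ and an end of $e$ have total coefficient $O(\gamma d_t)$, and each has $O(n^4)$ paths through $e$. The other squares involving $t$ have total coefficient $O(\gamma d_tn)$, and each has $O(n^3)$ paths through $e$. So $w_t(e)$ changes by
$$O\bigl(\gamma d_t/(\alpha n)\bigr)=O(\alpha d_t/n)<d_t/D .$$
All weights stay nonnegative, and (W1)–(W3) now hold.

### Step 6. Rounding

We first round with bounded error. Suppose that $J>0$ weights lie strictly between 0 and 1, and treat all other weights as fixed. At most $J/2$ equations (W1) involve these $J$ variables. Each variable occurs in three equations from (W2) and (W3), so fewer than $J/2$ of those equations contain more than six variables. We can therefore move in a nonzero direction that preserves all the equations just counted, until another weight becomes integral.

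Repeating this gives an integral assignment that satisfies (W1) and violates each other equation by at most 6.

Next we repair (W2). Form a digraph on the slots of a bundle, over all cuts. It has an arc $\sigma\to\sigma'$ if a free edge now assigned to $\sigma$ also lies in $\sigma'$. Let $R$ be the set of slots reachable from a slot that exceeds its demand.

Every free edge assigned to a slot in $R$ lies only in slots of $R$, so Step 5 placed all its weight in $R$. Hence the total demand of $R$ is at least the number of edges assigned to $R$, and some slot of $R$ is below its demand. Shifting edges along a path to that slot removes one unit of excess, using at most $2T$ reassignments.

There are at most $q^6$ slots, so at most $12q^{10}$ reassignments restore (W2). Now $|g(v,t)|\le q^{11}$, and the planted edges are untouched.

Apply Lemma 7 with $b_t=q^{11}$. It writes $g$ as a sum of squares, with each vertex in $O(q^{15})$ of them. Greedily choose edge-disjoint paths from (P2), one for each square. Never use, as an inner vertex, a vertex that already has $\sqrt n$ used edges.

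At all times, there are $O(\sqrt n\,q^{15})$ such vertices, and every vertex has $O(\sqrt n)$ used edges. By (∗), only $O(n^{4.5}q^{15})<n^5/q^{55}$ paths are excluded at any step. So the greedy choice succeeds.

Switch each chosen path by 1. The result is an integral assignment satisfying (W1) and (W3). Each cut $t$ thus receives a $d_t$-regular bipartite spanning subgraph. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** We may assume that $n$ is large. Take a proper edge coloring with $D=\chi'(G)\le n$ colors, and add $3n$ isolated vertices. Extend the color classes one at a time to perfect matchings by adding new edges. This is possible by Dirac's theorem applied to the complement: each class misses an even number of vertices, at least $3n$, and the current graph has maximum degree at most $n$.

A decomposition of the enlarged graph as in the theorem restricts to a decomposition of $G$ whose maximum degrees sum to at most $D$. By Kőnig's theorem the sum is exactly $D$. So we may assume that $G$ is $D$-regular with a given 1-factorization, and we again write $n$ for its order.

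If $D\le n^{1-1/400000}$, use the color classes themselves. Otherwise put $\alpha=q^{-1/100}$ and $\rho=\alpha^8$. Lemma 5 gives a partition into $2\alpha$-linked clusters. Apply the following operations for as long as possible.

1. If a bundle $B$ avoids hubs and a vertex meets more than $\rho|B|$ of its edges, make that vertex a hub.
2. If a bundle has fewer than $n/q$ edges, delete all color classes that meet it.

Operation 1 shrinks its bundle by a factor of at most $1-\rho$. It is therefore applied at most $1+2\rho^{-1}\ln n$ times for each of at most $1/\alpha$ pairs of clusters. So the final number $r$ of parts is at most $q^{1/10}$.

Operation 2 is applied at most once for each pair of parts. Hence at most $r^2n/q\le nq^{-4/5}$ color classes are deleted. The remaining graph is regular, its clusters are $\alpha$-linked by (∗), and (A2) holds with $p=0$.

The remaining color classes form an outline. Balance it by Lemma 6 with $S=\emptyset$. Each type is now a vector with at most $r^2$ coordinates, and each coordinate ranges over three consecutive integers. In particular, (A3) holds.

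Suppose that $s$ types occur, where $2^s>(2n+1)^{r^2+1}$. By the pigeonhole principle, two different sets of types have the same size and the same sum. We may take them disjoint. Let $\mu$ be the least multiplicity in the first set. Replace $\mu$ copies of every type in the first set by $\mu$ copies of every type in the second.

The number of colors and all bundle totals are unchanged, so the new types are realized by an outline. Fewer types now occur. Repeating this leaves at most $(r^2+1)\log_2(2n+1)\le q$ types.

Theorem 8 applies with $P=\emptyset$. Together with the deleted matchings, it gives at most $q^4+nq^{-4/5}=O(n^{1-2\varepsilon})$ regular bipartite graphs whose degrees sum to $D$. ∎

**Proof of Theorem 2.** Let $s=O(n^{1-2\varepsilon})$ be the bound in Theorem 1. By that theorem and Kőnig's theorem, a subgraph is $D$-edge-colorable if and only if it splits into $s$ bipartite graphs, possibly empty, whose maximum degrees sum to at most $D$.

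Try all $2^{ns}$ sequences of $s$ cuts. For each sequence, process the edges one by one. Each edge is either discarded or assigned to a cut that it crosses. Use dynamic programming, where a state records the degree of every vertex in each of the $s$ graphs. There are at most $n^{ns}$ states.

A final state determines both the number of edges kept and the sum of the maximum degrees. Choose a best reachable state with sum at most $D$, recover its bipartite graphs, and color them with disjoint sets of colors. This solves ECS in time $2^{O(ns\log n)}=2^{O(n^{2-\varepsilon})}$. Trying all $D\le n$ gives an optimal edge coloring. ∎

## 6. Proof of Theorem 3

We now need a reduction to regular graphs that does not use a known coloring. We also need an efficient way to handle small bundles.

**Lemma 9.** Let $G$ have maximum degree at most $D$, where $16\le D\le n$. In polynomial time one can construct a $D$-regular supergraph on $O(n)$ vertices that is $D$-edge-colorable if and only if $G$ is.

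*Proof.* We enlarge the graph in three stages, each of which preserves $D$-edge-colorability.

*Stage 1.* Call $D-\deg v$ the deficiency of $v$. For each power of two $s\le D$, split the vertices with deficiency in $[s,2s)$ into groups of size $\lceil s/8\rceil$, with at most one smaller group. Give each group $2s$ new vertices, and join each member $v$ to $D-\deg v$ of them. This adds $O(n)$ vertices, each of degree at most $\lceil D/8\rceil$.

A coloring extends one member at a time. We must match the colors missing at $v$ to its new neighbors. Each of the fewer than $s/8$ earlier members of the group forbids only a matching of such pairs. The allowed pairs thus form a balanced bipartite graph with minimum degree at least half its side size. By Hall's theorem it has a perfect matching.

*Stage 2.* Put $a=\lfloor D/2\rfloor$, and let $Z$ be the set of new vertices. Add isolated vertices to $Z$ until $|Z|$ is a multiple of $a$ and at least $10a$. Take two copies of the whole graph, so that $\sum_{z\in Z}(a-\deg z)$ is even.

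We add edges inside $Z$ until all its vertices have degree $a$. If two vertices of $Z$ with degree below $a$ are nonadjacent, join them. Otherwise there are at most $a$ such vertices, so $Z$ spans at least $(|Z|-a)a/4>2a^2$ edges. Choose two such vertices $u,v$, taking $u=v$ if there is only one; it then lacks at least two edges. Some edge $xy$ inside $Z$ avoids $N[u]\cup N[v]$. Replace it by $ux$ and $vy$.

Every edge inside $Z$ meets at most $2a-2<D$ other edges, so a coloring extends greedily.

*Stage 3.* This stage follows the proof of Ryser's theorem on Latin rectangles [18]. Take a mirror copy of the graph, colored identically. Split $Z$ into sets $Y$ of size $a$, with mirror images $Y'$. For each $Y$, add sets $R,R'$ of $D-a$ vertices each. Add all edges between $Y$ and $R$, between $R$ and $R'$, and between $R'$ and $Y'$. The result is $D$-regular and has $O(n)$ vertices.

The bipartite graph joining each vertex of $Y$ to its missing colors has maximum degree $D-a$. Color its edges with the elements of $R$, by Kőnig's theorem. This specifies a proper coloring of the edges between $Y$ and $R$.

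Each color is now present at exactly $a$ of the $D$ vertices of $R\cup Y'$. So the bipartite graph joining these vertices to their missing colors is $(D-a)$-regular. Coloring its edges with the elements of $R'$ completes the extension. ∎

A **conflict** in an edge coloring is a pair of adjacent edges with the same color.

**Lemma 10.** Let the edges of a graph $H$ carry labels from a set of size $\lambda\ge1$, and let $p\ge1$. In polynomial time one can find $Z\subseteq V(H)$ and $F\subseteq E(H)$, of size polynomial in $\lambda$ and $p$, with the following property. Suppose that a coloring has at most $p$ edges of each color, no conflict at a vertex of $Z$, and no conflict between two edges of $F$. Then there is a proper coloring with the same number of edges of each label in each color.

*Proof.* Put $M=20p\lambda$. For each label, put into $Z$ the $M$ vertices of highest degree in that label, or all vertices if there are fewer than $M$. Let $\delta_\ell$ be the largest degree in label $\ell$ of a vertex outside $Z$, or 0 if there is none. Call $\ell$ *thick* if $\delta_\ell\ge\lambda M$.

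Obtain $H_0$ by removing the edges that have a thick label and no end in $Z$. In $H_0$, vertices outside $Z$ have degree at most $C=2\lambda^2M$. Group the edges of $H_0$ by their label and their set of ends in $Z$. Let $F$ be the union of the groups with at most $4pC$ edges.

Every conflict in $H_0$ involves an edge $e\notin F$. Let its color be $a$. Choose $f$ in the group of $e$ such that:

- no end of $f$ outside $Z$ is incident with color $a$;
- the color of $f$ does not occur in $H_0$ at an end of $e$ outside $Z$.

Each condition excludes at most $2pC$ edges, so $f$ exists. Exchange the colors of $e$ and $f$. This leaves the colors at each vertex of $Z$ unchanged, does not touch $F$, and reduces the number of conflicts in $H_0$. Repeat until $H_0$ is properly colored.

Now restore the removed edges one thick label at a time, in increasing order of $\delta_\ell$. After label $\ell$ is restored, vertices outside $Z$ have degree at most $|Z|+\lambda\delta_\ell\le(\lambda+1)\delta_\ell$ in the current graph. Every conflict in that graph involves a newly restored edge $e$. Let its color be $a$.

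At most $2p$ vertices are incident with color $a$. The number of edges of $H$ with label $\ell$ that avoid all of them is at least
$$(M-2p)(\delta_\ell-2p)/2>2p(\lambda+1)\delta_\ell .$$
So one such edge $f$ has a color that does not occur at the ends of $e$ in the current graph. Exchange the colors of $e$ and $f$. This reduces the number of conflicts in the current graph and creates none at $Z$. Repeat until the current graph is properly colored, then move to the next label.

All exchanges are between edges with the same label, which proves the lemma. ∎

**Proof of Theorem 3.** By Vizing's theorem it suffices to decide colorability with $D=\Delta$ colors. Whenever $n$ is below a computable function of $\lceil n/\Delta\rceil$, we use brute force. So, by Lemma 9, we may assume that $G$ is $D$-regular, that $n\le kD$ for a parameter $k$, and that $n$ is sufficiently large in terms of $k$. Below, *bounded* means bounded by a computable function of $k$. Put
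$$\alpha=\min\{\alpha_0,2^{-34}k^{-18}\},\qquad\rho=\alpha^8,\qquad\beta=\alpha\rho/10 .$$

*The frame.* Start with the $2\alpha$-linked clusters from Lemma 5, and let $r$ denote the current number of parts. Suppose that some bundle $B$ avoids hubs, and that some set of at most $6r^2+1$ cluster vertices has degree sum in $B$ greater than $\beta\rho\max\{|B|,D\}$. Make these vertices hubs, and repeat. The condition is tested by sorting degrees.

When $B$ is first used, we have $|B|<(6r^2+1)D/(\beta\rho)$. Each use removes at least $\beta\rho D/2$ of its edges. So $B$ is used at most $2(6r^2+1)/(\beta\rho)^2$ times, where $r$ is taken at its first use. There are at most $1/\alpha$ such bundles. Induction in their order of first use shows that the final $r$ is bounded. By (∗), the final clusters are $\alpha$-linked.

Call a bundle *small* if it has at most $D$ edges, and *large* otherwise. All bundles at hubs are small. Let $S$ be the union of the small bundles, and put $p=3r^2$. A **certificate** is an outline with $D$ colors such that:

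- it is proper on $S$;
- each color has at most $p$ edges in $S$;
- $\bigl|x_c(B)-|B|/D\bigr|\le2$ for every color $c$ and every large bundle $B$.

*A $D$-edge-colorable graph has a certificate.* Apply Lemma 6 to a 1-factorization. This gives the first and third conditions. Every color has $n/2=|E(G)|/D$ edges, so it has at most $|S|/D+2r^2\le p$ edges in $S$.

*A graph with a certificate is $D$-edge-colorable.* For a small bundle $B$, put $\theta_B=n/q$ if $B$ meets a hub, and $\theta_B=\beta D$ otherwise. Initially no color is *reserved*. While some small bundle has at least one but fewer than $\theta_B$ edges of unreserved colors, reserve all colors on those edges. Each bundle is used at most once, so at most
$$\beta D/\alpha+r^2n/q\le\rho D/3$$
colors are reserved.

Let $P$ be the set of $S$-edges with reserved colors. Apply Lemma 6, with no properness requirement, to the subgraph formed by the unreserved colors. We check the hypotheses of Theorem 8.

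- **(A1).** The pinned edges of a color form a matching of size at most $p$. Reserved colors do not occur in small bundles of $G-P$. In a large bundle they occupy at most $(\rho D/3)(3|B|/D)=\rho|B|$ edges.
- **(A2).** Each surviving small bundle has at least $\theta_B\ge n/q$ edges. For bundles avoiding hubs, the bound for $2p+1$ vertices follows from the stopping rule of the frame construction. For bundles at hubs, it follows from $2p+1\le\rho n/q$.
- **(A3).** On a large bundle, the average over unreserved colors is within 2 of $|B|/D$, and each unreserved color is within 2 of that average. On a small bundle that average is at most 2, so every count lies in $[0,4]$.
- **(A4).** The number of types is bounded, by (A1) and (A3), and so is at most $q$.

The numerical hypotheses hold because $n$ is large. Theorem 8 gives $\chi'(G)=D$.

*Deciding whether a certificate exists.* Apply Lemma 10 to $S$, labeled by its bundles, to obtain $Z$ and $F$. Partition $S$ into classes. Each edge of $F$ is its own class, and the other edges are classified by their bundle and their ends in $Z$. The number of classes is bounded.

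A *pattern* specifies how many edges one color takes from each class and each large bundle. Call it *admissible* if it meets all of these conditions:

- it has total degree $|X|$ on each part $X$;
- it has at most $p$ edges in $S$;
- it is within 2 of $|B|/D$ on every large bundle $B$;
- its $S$-edges have no conflict at $Z$ and no conflict within $F$.

These conditions depend only on the pattern, and the number of admissible patterns is bounded.

Introduce one nonnegative integer variable for each admissible pattern. Require that the variables sum to $D$ and that the patterns use exactly the number of edges available in every class and every large bundle. A certificate gives a solution. Conversely, a solution gives an outline, which Lemma 10 turns into a certificate.

Integer feasibility is fixed-parameter tractable in the number of variables, by Lenstra's theorem [15]. This completes the algorithm. ∎

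**Proof of Corollary 4.** A graph is $\Delta$-edge-colorable if and only if the subgraph induced by its vertices of maximum degree and their neighbors is [16]; see also [9, 11]. This subgraph has maximum degree $\Delta$ and at most $h(\Delta+1)\le2h\Delta$ vertices. Theorem 3 applies.

For ECS with $D$ colors, Vizing's theorem shows that an optimal solution deletes at most $\xi$ edges. Try all such deletion sets. Each resulting graph has at most $2\xi$ vertices of degree at least $D$, so the first part decides whether it is $D$-edge-colorable. ∎

## 7. What remains open

Our exponent saving is very small, and the function $f$ grows very fast. The results do not decide whether Edge Coloring can be solved in time $2^{O(n\log n)}$, whether it has a polynomial kernel in $h$, or whether ECS is fixed-parameter tractable in $\xi$ alone.
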